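\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\numberwithin{equation}{section}
\def\R{\mathbb{R}}\def\ez{\epsilon}\def\p{\partial}\def\ub{\underline{u}}
\def\fh{\mathfrak{h}}\def\fe{\mathfrak{e}}\def\fa{\mathfrak{a}}
\def\cX{\mathcal{X}}\def\cY{\mathcal{Y}}\def\cP{\mathcal{P}}\def\cA{\mathcal{A}}
\def\bw{\mathbf{w}}\def\dd{\,\mathrm{d}}\def\HH{\mathbb{H}^3}\def\DD{\mathbb{D}}

\begin{document}
\title{Global stability of the expanding vacuum bubble in three space dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent{\bf Abstract}\ \ We study Coleman's bubble of true vacuum, the Lorentz invariant solution of the scalar field equation with a tilted quartic double-well potential in $\R^{1+3}$. For every such potential we prove that the bubble is asymptotically stable under small, regular and decaying perturbations, with no symmetry or support assumption. The solution converges uniformly in space, at a polynomial rate, to the bubble translated by a vector which depends on the direction. We compute this shift to first order and show that in general no single Poincar\'e transformation can replace it.

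\section{Introduction}

Let $0<\mu<\frac12$ and $\Box=-\p_t^2+\Delta$. We consider
\begin{equation}\label{eq}
\Box\phi=V'(\phi):=\phi(\phi-\mu)(\phi-1),\qquad (t,x)\in\R^{1+3},
\end{equation}
where $V(0)=0$. The potential has a local minimum at $0$ (the false vacuum) and a lower minimum at $1$ (the true vacuum). Every quartic double well with minima of different heights takes this form after an affine change of $\phi$ and a dilation. Let $\Phi=\Phi(\rho)$ be the positive decaying radial solution of
\begin{equation}\label{bounce}
\Delta_{\R^4}\Phi=V'(\Phi).
\end{equation}
The function $Q$ given by $Q(\rho^2)=\Phi(\rho)$ extends analytically to $\R$, and
\[
\phi_*(t,x):=Q(|x|^2-t^2)
\]
solves \eqref{eq}. This is the bubble introduced by Coleman \cite{Co} to describe the decay of a false vacuum. Its wall accelerates forever along a hyperboloid, and behind the wall the field oscillates down to the true vacuum. We prescribe the data
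\begin{equation}\label{data}
(\phi,\p_t\phi)|_{t=0}=(\Phi(|x|)+w_0,\ w_1).
\end{equation}
Smooth data give a unique global smooth solution by J\"orgens' theorem \cite{Jo}. The question is whether this solution keeps the shape of the bubble.

Linear perturbations of the bubble have been studied in physics by Adams, Freese and Widrow \cite{AFW}, Garriga and Vilenkin \cite{GV}, and Vachaspati and Vilenkin \cite{VV}. In the thin-wall approximation the wall is a timelike hypersurface of constant mean curvature. Galv\~ao-Sousa and Jerrard \cite{GJ} justified this law in a singular limit, on bounded time intervals. The closest result to ours is due to Wong \cite{Wo}. For the constant mean curvature equation he proved future stability of the expanding solution in a sense adapted to its horizons, and he showed that finitely many modulation parameters cannot suffice. That model contains neither the profile of the wall nor the fields on its two sides. For field equations, asymptotic stability is known for planar kinks in three dimensions \cite{Cu}, and there is recent progress on kinks \cite{CLY} and vortices \cite{LPPSS}; these solitons are at rest or move uniformly. To our knowledge, the nonlinear stability of $\phi_*$ has remained open, even in spherical symmetry.

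In this paper we prove it for all $\mu\in(0,\frac12)$, without symmetry and without any unverified spectral hypothesis. We use the two-region scheme which Zhang \cite{Zh}, building on Huneau and Stingo \cite{HS}, applied to the Dirac-Klein-Gordon system. In that scheme a weighted energy estimate is closed outside a light cone with no input from the inside. Its output then supplies the data for estimates on hyperboloids, in the spirit of Klainerman \cite{Kl}.

\medskip
\noindent{\bf Main difficulties and key ideas.} There are three obstacles to applying this scheme here: $a)$ the wall has thickness $t^{-1}$, so a displacement of size $\ez$ eventually makes $\phi-\phi_*$ of size one; $b)$ distant parts of the wall lose causal contact, so they are displaced independently; $c)$ the null hypersurface separating the two regions is not known in advance, and the field behind it has infinite energy on hyperboloids.

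We treat the exterior one direction at a time. The causal past of a piece of wall moving in a direction $\omega$ is a half-space bounded by a null plane. There the linearized equation separates, as in \cite{VV}, into a damped wave equation on de Sitter space with values in a weighted space of radial profiles. We show that only three modes fail to decay, and all three are translations. We remove them by choosing the vertex of the region with a shooting argument, as in \cite{CMM}. The norm in which we see the decay is modelled on those used for self-similar blowup \cite{DS}.

To get inside the light cone we repeat the estimate with the vertex moved slightly to the future. The three modes are then controlled by the first estimate. In the interior we replace the hyperboloids by a level set of $\phi$ and its parallel hypersurfaces. On these a crude local energy bound, combined with interpolation, reduces the problem to an ordinary differential equation.

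\medskip
We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on $\mu$ unless stated otherwise, and $A\simeq B$ if also $B\lesssim A$. We set $\langle a\rangle=(1+|a|^2)^{1/2}$. Our first result is the following.

\begin{thm}\label{thm1}
Let $0<\mu<\frac12$ and $N=40$. There exist $\ez_0,\gamma>0$ with the following property. Let $0<\ez<\ez_0$, and let $(w_0,w_1)$ be smooth with
\begin{equation}\label{small}
\sum_{|\alpha|\le N}\|\langle x\rangle^N\p^\alpha w_0\|_{L^2(\R^3)}+\sum_{|\alpha|\le N-1}\|\langle x\rangle^N\p^\alpha w_1\|_{L^2(\R^3)}\le\ez .
\end{equation}
Then there is a continuous map $b=(b^0,\vec b):\mathbb S^2\to\R^{1+3}$ with $|b|\lesssim\ez$ such that the solution of \eqref{eq}, \eqref{data} satisfies
\begin{equation}\label{main}
\big|\phi\big(b(\omega)+(t,r\omega)\big)-Q(r^2-t^2)\big|\lesssim\ez\,\langle t+r\rangle^{-\gamma}\langle r^2-t^2\rangle^{-\frac34+\frac\gamma2}
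\end{equation}
for all $t,r\ge0$ and $\omega\in\mathbb S^2$. Every $x$ with $|x|\ge1$ has the form $\vec b(\omega)+r\omega$, and for $r\le1$ the estimate also holds with $b$ replaced by $0$.
\end{thm}

Thus the error is $O(\ez t^{-\gamma})$ on all of space and $O(\ez t^{-3/2})$ on compact sets. The second result shows that the dependence on $\omega$ is necessary.

\begin{thm}\label{thm2}
In Theorem \ref{thm1}, the function $f(\omega):=b^0(\omega)-\vec b(\omega)\cdot\omega$ satisfies
\begin{equation}\label{shift}
f(\omega)=\Big(\pi\int_0^\infty\rho\,\Phi'(\rho)^2\dd\rho\Big)^{-1}\int_{x\cdot\omega>0}\frac{\Phi'(|x|)}{|x|}\big(w_0+(x\cdot\omega)w_1\big)\dd x+O(\ez^2).
\end{equation}
There are arbitrarily small $w_0,w_1\in C_c^\infty$ for which $\phi$ does not converge in $L^\infty_x$, as $t\to\infty$, to any Poincar\'e transform of $\phi_*$.
\end{thm}

Section \ref{s2} contains the notation and the linear estimates. Sections \ref{s3} and \ref{s4} treat the exterior and interior regions and prove Theorem \ref{thm1}. Theorem \ref{thm2} is proved in Section \ref{s5}.

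\section{Preliminaries}\label{s2}

\subsection{Notations}

Points are denoted by $X=(t,x)$, and $\sigma(X)=|x|^2-t^2$. Given $\omega\in\mathbb S^2$, we rotate so that $\omega=e_1$ and put
\[
u=t-x_1,\qquad \ub=t+x_1,\qquad x'=(x_2,x_3).
\]
No constant will depend on $\omega$. Let $\Lambda_\theta$ be the boost $(\ub,u,x')\mapsto(e^\theta\ub,e^{-\theta}u,x')$, and let $\mathsf E_\omega=\{\ub=0\}$.

Let $\DD$ be the closed unit disc in $\R^2$. The exterior region $\mathscr W_\omega$ is parametrized by
\begin{equation}\label{coord}
\ub=\rho e^T,\quad u=-\rho e^{-T}(1-|\xi|^2),\quad x'=\rho\xi,\qquad \rho>0,\ T\ge0,\ \xi\in\DD .
\end{equation}
Here $\sigma=\rho^2$, and $\Lambda_\theta$ acts by $T\mapsto T+\theta$. With $\eta=e^{-T}\xi$, the Minkowski metric is $\mathrm d\rho^2+\rho^2(-\mathrm dT^2+e^{2T}|\mathrm d\eta|^2)$ and the volume element is $\rho^3\dd\rho\dd T\dd\xi$. We write $\p_T$ for the derivative at fixed $\xi$, and $D=\p_T+\xi\cdot\nabla_\xi$ for the derivative at fixed $\eta$. Then
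\begin{equation}\label{P}
\begin{split}
\cP&:=\rho^2\big(-\Box+V''(\Phi)\big)=D^2+2D-\Delta_\xi+\cA,\\
\cA&:=-\rho^{-1}\p_\rho(\rho^3\p_\rho)+\rho^2V''(\Phi).
\end{split}
\end{equation}
Note that $\p_T$ commutes with $\cP$, and that $\p_\eta$ commutes with $D$.

For functions of $\rho$ we use the spaces $\fh$, $\fe$ and the form $\fa$ given by
\[
\|w\|_\fh^2=\int_0^\infty w^2\rho\dd\rho,\quad
\|w\|_\fe^2=\int_0^\infty(w_\rho^2+w^2)\rho^3\dd\rho,\quad
\fa(w)=\int_0^\infty\big(w_\rho^2+V''(\Phi)w^2\big)\rho^3\dd\rho .
\]
Thus $\fe=H^1_{\rm rad}(\R^4)$, and $\fa$ is the form of $\cA$ in $\fh$. Fix $k=14$. For $\bw=(w,Dw)$ at a given $T$, set
\[
\|\bw\|_\cX=\|w\|_{H^k(\DD;\fe)}+\|w\|_{H^{k+1}(\DD;\fh)}+\|Dw\|_{H^k(\DD;\fh)},\qquad \|F\|_\cY=\|F\|_{H^k(\DD;\fh)}.
\]

\subsection{The profile of the bubble}

We use two known results. First, \eqref{bounce} has exactly one positive decaying solution up to translations, and the kernel of $-\Delta+V''(\Phi)$ in $H^1(\R^4)$ is spanned by the four derivatives $\p_i\Phi$ \cite{LR}. (After rescaling, \eqref{bounce} is the double-power equation of \cite{LR} with exponents $3$ and $2$ and parameter $\mu/(1+\mu)^2\in(0,\frac29)$.) Second, a positive radial solution is obtained by minimizing $\int|\nabla\phi|^2$ at a fixed negative value of $\int V(\phi)$; it satisfies $0<\Phi<1$ and $\Phi'<0$ for $\rho>0$, and it decays exponentially with its derivatives \cite{CGM,BL}. By the second variation, $\fa\ge0$ on a subspace of $\fe$ of codimension one.

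\begin{lem}\label{coer}
We have $\cA\Phi'=-3\Phi'$, and $\fa(z)\gtrsim\|z\|_\fe^2$ whenever $\langle z,\Phi'\rangle_\fh=0$.
\end{lem}

\begin{proof}
The identity follows by differentiating \eqref{bounce}. Hence $\fa(\Phi')<0$, and the functions $z$ in the statement form the $\fa$-orthogonal complement of $\Phi'$. Since $\fa$ has no negative subspace of dimension two, it is nonnegative on this complement. If $\fa(z)=0$ there, the Cauchy-Schwarz inequality shows that $z$ is a radial element of the kernel, so $z=0$. Finally, $\fa$ differs from the coercive form $\int(z_\rho^2+\mu z^2)\rho^3\dd\rho$ by a compact form, so positivity implies coercivity.
\end{proof}

The function $Q$ is the analytic solution of $4\sigma Q''+8Q'=V'(Q)$ with $Q(0)=\Phi(0)$. Put $q(s)=Q(-s^2)$ and $M^2=V''(1)=1-\mu$.

\begin{lem}\label{prof}
We have $Q'<0$ on a neighbourhood of $[0,\infty)$, and $|q(s)-1|+|q'(s)|\lesssim\langle s\rangle^{-3/2}$.
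\end{lem}

\begin{proof}
The quantity $\frac12\Phi'^2-V(\Phi)$ decreases strictly to $0$, so $V(\Phi(0))<0$. Hence $\mu<\Phi(0)<1$ and $8Q'(0)=V'(\Phi(0))<0$, which gives the first claim.

We have $q''+\frac3sq'+V'(q)=0$, so $e:=\frac12q'^2+V(q)-V(1)$ is nonincreasing. Thus $q$ exists for all $s$ and stays in a compact subinterval of $(\mu,\infty)$, on which $(q-1)V'(q)\simeq(q-1)^2\simeq V(q)-V(1)$. For large $s$ the function $\tilde e=e+\frac3{2s}(q-1)q'$ is comparable to $e$, and
\[
\tilde e'=-\frac3{2s}\big(q'^2+(q-1)V'(q)\big)+O(s^{-2}e).
\]
This first gives $e\lesssim s^{-c}$ for some $c>0$. The bracket equals $2e+O(e^{3/2})$, so a second integration gives $e\lesssim s^{-3}$.
\end{proof}

\subsection{Sobolev and Hardy inequalities}

For radial functions on $\R^4$, the Hardy and radial Sobolev inequalities read
\begin{equation}\label{sob}
\|w\|_\fh+\sup_\rho\rho\langle\rho\rangle^{1/2}|w(\rho)|\lesssim\|w\|_\fe .
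\end{equation}
In particular
\[
\|\rho^2w_1w_2\|_\fh\le\|\rho w_1\|_\infty\|\rho w_2\|_\fh,\qquad
\|\rho^2w_1w_2w_3\|_\fh\le\|\rho w_1\|_\infty\|\rho w_2\|_\infty\|w_3\|_\fh
\]
are bounded by the products of the $\fe$-norms. The Leibniz rule and the embedding $H^2(\DD)\subset L^\infty$ now give
\begin{equation}\label{prod}
\|\rho^2w_1\cdots w_m\|_\cY\lesssim\prod_{i=1}^m\|w_i\|_{H^k(\DD;\fe)},\qquad m=2,3 .
\end{equation}

\subsection{Estimates away from the light cone}

\begin{lem}\label{far}
Let $0<\vartheta<1$ and $R>0$, and assume \eqref{small} with $\ez\le1$. Then
\[
|\p^\alpha(\phi-\phi_*)|\le C_{\vartheta,R}\,\ez\langle x\rangle^{-N}\qquad\text{for } |t|\le\vartheta|x|+R,\quad|\alpha|\le N-2 .
\]
\end{lem}

\begin{proof}
On compact sets this follows from the Lipschitz dependence of the flow on the data in $H^N\times H^{N-1}$. Let $(t_0,x_0)$ be a point of the region with $|x_0|$ large and, say, $t_0\ge0$. The difference $\psi=\phi-\phi_*$ solves
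\[
-\Box\psi+\mu\psi=(\mu-V''(\phi_*))\psi-\tfrac12V'''(\phi_*)\psi^2-\psi^3 .
\]
On the cone $\{|x-x_0|\le1+t_0-t,\ 0\le t\le t_0\}$ we have $|x|-t\ge c|x_0|$. So $\phi_*$ and its derivatives are $O(e^{-c'|x_0|})$ there. The $H^N\times H^{N-1}$ energy norm $E(t)$ of $\psi$ on the sections of the cone therefore satisfies
\[
E(0)\lesssim\ez|x_0|^{-N},\qquad E'\lesssim(e^{-c'|x_0|}+E+E^2)E .
\]
Since $t_0\le|x_0|$, we obtain $E(t_0)\le2E(0)$ for large $|x_0|$. We conclude by Sobolev embedding, using the equation for the time derivatives.
\end{proof}

For bounded $T$, any translate of $\mathscr W_\omega$ lies in a region of this type. Each $\p_T$ or $\p_\xi$ costs one derivative and one factor $\rho$. Hence all the norms used below are finite and depend continuously on $T$ and on the translation, and the integrations by parts in $\rho$ produce no boundary terms.

\subsection{Energy estimates for the linearized equation}

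For a function $w$ on $\mathscr W_\omega$, write $w=h(T,\xi)\Phi'+z$ with $\langle z,\Phi'\rangle_\fh=0$. Define
\begin{gather*}
h_+=Dh+3h,\qquad h_-=Dh-h,\qquad \lambda=(\lambda_0,\lambda_1,\lambda_2)=(h_+,\nabla_\xi h_+)|_{\xi=0},\\
\ell=\tfrac14(\lambda_0+\lambda_1\xi_1+\lambda_2\xi_2),\qquad S=\|\bw-(\ell\Phi',\ell\Phi')\|_\cX .
\end{gather*}
Then $\|\bw\|_\cX\simeq S+|\lambda|$. For $b\in\mathsf E_\omega$ with coordinates $(u_b,b')$ we have
\begin{equation}\label{modes}
b^\alpha\p_\alpha\phi_*=\big(-\tfrac12u_be^T+b'\cdot\xi\big)\Phi' .
\end{equation}
For this function $S=0$ and $\lambda(0)=(-2u_b,4b')$.

\begin{prop}\label{lin}
There is $\gamma\in(0,\frac1{10}]$ such that, if $\cP w=F$, then
\begin{gather}
S(T)\lesssim e^{-2\gamma T}S(0)+\int_0^Te^{-2\gamma(T-T')}\|F(T')\|_\cY\dd T',\label{stab}\\
|\lambda_0'-\lambda_0|+|\lambda_1'|+|\lambda_2'|\lesssim S+\|F\|_\cY .\label{unst}
\end{gather}
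\end{prop}

\begin{proof}
Decompose $F=g\Phi'+F^\perp$ in the same way as $w$. By Lemma \ref{coer},
\begin{equation}\label{split}
D^2h+2Dh-\Delta_\xi h-3h=g,\qquad D^2z+2Dz-\Delta_\xi z+\cA z=F^\perp .
\end{equation}
In this proof $\p^\alpha=\p_\xi^\alpha$.

\smallskip\noindent{\bf Step 1. Derivatives of order at least two.} Suppose that
\[
D^2\psi+cD\psi-\Delta_\xi\psi+\cA\psi=G,\qquad \psi\perp\Phi',
\]
and set $E=\int_\DD\big(\|D\psi\|_\fh^2+\|\nabla_\xi\psi\|_\fh^2+\fa(\psi)\big)\dd\xi$. Multiply by $D\psi$ and integrate over $|\eta|\le e^{-T}$. The boundary is null and $\fa(\psi)\ge0$, so the boundary term has a favourable sign. Since $\mathrm d\xi=e^{2T}\mathrm d\eta$, we get
\begin{equation}\label{en}
E'\le2E-2c\|D\psi\|^2-2\|\nabla_\xi\psi\|^2+2\|D\psi\|\,\|G\|,
\end{equation}
with norms in $L^2(\DD;\fh)$. The same holds for scalar $\psi$ when $\cA$ and $\fa$ are omitted.

Apply \eqref{en} to $\psi=\p_\eta^\alpha z$, for which $c=2$. Apply it also to $\psi=e^{-T}\p_\eta^\alpha h$, which solves the scalar equation with $c=4$; in this case the two negative terms absorb $2E$. It follows that
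\[
E_\alpha:=\int_\DD\Big(\|\p^\alpha Dz\|_\fh^2+\|\nabla_\xi\p^\alpha z\|_\fh^2+\fa(\p^\alpha z)+|\p^\alpha h_-|^2+|\nabla_\xi\p^\alpha h|^2\Big)\dd\xi
\]
satisfies $E_\alpha'\le2(1-|\alpha|)E_\alpha+CE_\alpha^{1/2}\|F\|_\cY$ for $|\alpha|\le k$. Hence
\begin{equation}\label{high}
\mathcal E'\le-\mathcal E+C\|F\|_\cY,\qquad \mathcal E:=\Big(\sum_{2\le|\alpha|\le k}E_\alpha\Big)^{1/2}.
\end{equation}

\smallskip\noindent{\bf Step 2. Taylor coefficients at $\xi=0$.} Recall that $4h=h_+-h_-$. By Lemma \ref{coer} and the Poincar\'e and Sobolev inequalities on $\DD$,
\begin{equation}\label{equiv}
S\simeq\mathcal E+\sum_{|\alpha|=2}|\p^\alpha h_+|+\sum_{|\alpha|\le1}\big(|\p^\alpha h_-|+\|\p^\alpha z\|_\fe+\|\p^\alpha Dz\|_\fh\big),
\end{equation}
where the terms in the sums are evaluated at $\xi=0$. At this point \eqref{split} gives
\begin{equation}\label{ode}
\begin{split}
(\p^\alpha h_+)'&=(1-|\alpha|)\,\p^\alpha h_++\p^\alpha(\Delta_\xi h+g),\\
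(\p^\alpha h_-)'&=-(3+|\alpha|)\,\p^\alpha h_-+\p^\alpha(\Delta_\xi h+g).
\end{split}
\end{equation}
The first line with $|\alpha|\le1$ is \eqref{unst}. For $|\alpha|=2$ it is damped, and its source is $O(\mathcal E+\|F\|_\cY)$. For $|\alpha|\le1$ the second line is damped, and its source is bounded by $\mathcal E$, $\|F\|_\cY$ and the first sum in \eqref{equiv}.

Finally let $\psi=\p_\eta^\alpha z|_{\xi=0}$ with $|\alpha|\le1$. Then $\psi''+2\psi'+\cA\psi=G$, where $\|G\|_\fh\lesssim e^{|\alpha|T}(\mathcal E+\|F\|_\cY)$. The functional $H=\|\psi'\|_\fh^2+\|\psi'+2\psi\|_\fh^2+2\fa(\psi)$ is comparable to $\|\psi'\|_\fh^2+\|\psi\|_\fe^2$, and
\[
H'=-4\big(\|\psi'\|_\fh^2+\fa(\psi)\big)+4\langle G,\psi'+\psi\rangle_\fh\le-cH+CH^{1/2}\|G\|_\fh .
\]
So the terms of \eqref{equiv} satisfy a triangular system of damped inequalities, beginning with \eqref{high}. Integrating them in this order gives \eqref{stab}, provided $2\gamma$ is smaller than all the damping rates.
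\end{proof}

\section{Estimates in the exterior region}\label{s3}

\subsection{Bootstrap setting and choice of the vertex}

\begin{prop}\label{ext}
If $\ez$ is small, there is a continuous map $\omega\mapsto b(\omega)\in\mathsf E_\omega$ with $|b|\lesssim\ez$ such that $w=\phi(b(\omega)+\cdot)-\phi_*$ satisfies $\|\bw(T)\|_\cX\lesssim\ez e^{-\gamma T}$. In particular, for some $C_0$,
\begin{equation}\label{pt}
|\phi(b(\omega)+X)-\phi_*(X)|\le C_0\,\ez\, e^{-\gamma T}\rho^{-1}\langle\rho\rangle^{-1/2},\qquad X\in\mathscr W_\omega .
\end{equation}
\end{prop}

\begin{proof}
Let $K\gg1$ and $K^2\ez\le1$. The implied constants in Steps 1 and 2 do not depend on $K$. We parametrize $b\in\mathsf E_\omega$ by $\beta=(-2u_b,4b')$ and consider all $|\beta|\le K\ez$. The function $w=\phi(b+\cdot)-\phi_*$ solves
\[
\cP w=F:=-\rho^2\big(\tfrac12V'''(\Phi)w^2+w^3\big).
\]
By Lemma \ref{far} and Taylor's formula, $w$ differs from \eqref{modes} by $O(\ez+|b|^2)$ in $\cX$ at $T=0$. Hence
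\begin{equation}\label{init}
S(0)\lesssim\ez,\qquad \lambda(0)=\beta+O(\ez).
\end{equation}
Put $\tilde\lambda=e^{\gamma T}\lambda$ and $T_\beta=\inf\{T\ge0:|\tilde\lambda(T)|\ge K\ez/2\}\in[0,\infty]$.

\smallskip\noindent{\bf Step 1. The stable part.} Assume that $S\le K\ez e^{-\gamma T}$ on an initial subinterval of $[0,T_\beta]$. Then $\|\bw\|_\cX\lesssim K\ez e^{-\gamma T}$, and \eqref{prod} gives $\|F\|_\cY\lesssim K^2\ez^2e^{-2\gamma T}$. By \eqref{stab},
\begin{equation}\label{impr}
S+\|F\|_\cY\lesssim\ez e^{-\gamma T}.
\end{equation}
For large $K$ this improves the assumption, so \eqref{impr} holds on all of $[0,T_\beta]$.

\smallskip\noindent{\bf Step 2. The translation modes.} Suppose that $T_\beta<\infty$ for every $\beta$. By \eqref{unst} and \eqref{impr}, at $T=T_\beta$ we have
\[
\tilde\lambda\cdot\tilde\lambda'\ge\gamma|\tilde\lambda|^2-C\ez|\tilde\lambda|>0
\]
if $K$ is large. Thus $T_\beta$ is continuous in $\beta$, and $\beta\mapsto\tilde\lambda(T_\beta)/|\tilde\lambda(T_\beta)|$ is a continuous map from the closed ball to $\mathbb S^2$. On the boundary of the ball, \eqref{init} shows that $T_\beta=0$ and that the map is homotopic to $\beta/|\beta|$. This is impossible. Hence $T_\beta=\infty$ for some $\beta$, which gives the bound in $\cX$. Then \eqref{pt} follows from \eqref{sob}.

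\smallskip\noindent{\bf Step 3. Uniqueness and continuity.} Suppose that $b,\tilde b\in\mathsf E_\omega$ both satisfy \eqref{pt}, with $d:=u_{\tilde b}-u_b\ge0$. Let $X_T$ be the point with $\rho=1$ and $\xi=0$. For large $T$ the point $X_T+b-\tilde b$ lies in $\mathscr W_\omega$, and its coordinates satisfy
\[
\tilde\rho^2=1+de^T+|b'-\tilde b'|^2,\qquad e^{\tilde T}=e^T/\tilde\rho\to\infty .
\]
Applying \eqref{pt} twice gives $\Phi(\tilde\rho)\to\Phi(1)$, so $b=\tilde b$. Finally, \eqref{pt} is preserved under limits of $(\omega,b)$. The bounded map $b(\omega)$ thus has a closed graph and is continuous.
\end{proof}

If $|x|\ge1$, the map $\omega\mapsto(x-\vec b(\omega))/|x-\vec b(\omega)|$ sends the closed hemisphere centred at $x/|x|$ into itself. By Brouwer's theorem,
\begin{equation}\label{cover}
x=\vec b(\omega)+r\omega\qquad\text{for some }\omega\in\mathbb S^2,\ r>0 .
\end{equation}

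\subsection{Improved estimates across the light cone}

Let $s_0>0$ be a small constant, and put $s_1=\frac32s_0$ and $a_0=(s_0,-s_0\omega)$. Using the coordinates \eqref{coord}, also for negative $T$, define
\[
\mathcal U=a_0+\{|T|<1,\ |\xi|<1,\ s_0/2<\rho<3\}.
\]
This open set contains the two segments
\begin{equation}\label{seg}
\{(s_0,r\omega):0\le r\le2\}\quad\text{and}\quad\{(t,0):s_0\le t\le s_1\}.
\end{equation}

\begin{prop}\label{cross}
If $s_0$ is fixed small enough and $\ez$ is then small enough, we have for all $\omega$ and all $\theta\ge0$
\begin{equation}\label{C}
\|\phi(b(\omega)+\Lambda_\theta\,\cdot)-\phi_*\|_{C^{10}(\mathcal U)}\lesssim\ez e^{-\gamma\theta}.
\end{equation}
\end{prop}

\begin{proof}
For $\theta\le1$ this follows from Lemma \ref{far}. Let $\theta\ge1$ and $a=\Lambda_\theta a_0$. On the part $0\le T\le\theta+1$ of $\mathscr W_\omega$, consider
\[
w(X)=\phi(b(\omega)+a+X)-\phi_*(a+X).
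\]
Here $\phi_*(a+X)=Q_\kappa:=Q(\rho^2-\kappa\rho)$, with $\kappa=2s_0e^{T-\theta}\le6s_0$. Thus
\begin{equation}\label{eqk}
\cP w=F:=-\rho^2\Big(\big(V''(Q_\kappa)-V''(\Phi)\big)w+\tfrac12V'''(Q_\kappa)w^2+w^3\Big).
\end{equation}
Until Step 3, the constants do not depend on $s_0$. Set
\[
\mathcal N(T)=\sum_{j\le k}\|\p_T^j\bw\|_\cX,\qquad m(T)=\sup_{T'\le T}e^{\gamma T'}\mathcal N(T').
\]
Lemma \ref{far} gives $m(0)\lesssim\ez$. We make the bootstrap assumption $m\le s_0$.

\smallskip\noindent{\bf Step 1. The stable parts.} The coefficients in \eqref{eqk} do not depend on $\xi$. The coefficient $V''(Q_\kappa)-V''(\Phi)$ and its $T$-derivatives are $O(s_0e^{-c\rho})$. By \eqref{prod} and \eqref{stab}, for $j\le k$,
\begin{equation}\label{Sj}
\|\p_T^jF\|_\cY+S[\p_T^jw]\lesssim(\ez+s_0m)e^{-\gamma T}.
\end{equation}

\smallskip\noindent{\bf Step 2. The translation modes.} Let $X$ have $\rho=1$ and $|\xi|\le\frac12$. The point $a+X$ has $\ub=e^T$, $u\ub\le\kappa-\frac34<0$ and $\sigma=1-\kappa$. So it lies in $\mathscr W_\omega$, at a time at least $T$, and \eqref{pt} gives $|w(X)|\lesssim\ez e^{-\gamma T}$. On the other hand $w(X)=\ell(\xi)\Phi'(1)+O(S[w])$, and $\Phi'(1)\neq0$. Therefore
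\[
|\lambda[w]|\lesssim\ez e^{-\gamma T}+S[w].
\]
Since $\lambda[\p_T^jw]=\lambda[\p_T^{j-1}w]'$, induction on $j$ using \eqref{unst} shows that $|\lambda[\p_T^jw]|$ also obeys the bound \eqref{Sj}. Hence $m\lesssim\ez+s_0m$. For small $s_0$ and $\ez\ll s_0$ this closes the bootstrap, and $\mathcal N\lesssim\ez e^{-\gamma T}$ on $[0,\theta+1]$.

\smallskip\noindent{\bf Step 3. Derivatives in $\rho$.} On $s_0/2\le\rho\le3$, the norm $\mathcal N$ bounds all $(T,\xi)$-derivatives of $w$ of order at most $k-2$ in $L^\infty_\xi H^1_\rho$. We solve \eqref{eqk} for $\p_\rho^2w$ and use induction on the number of $\rho$-derivatives. This bounds all derivatives of order at most $k-2$ in $L^\infty_\xi L^2_\rho$, and hence those of order at most $k-3$ pointwise. For $Y=a_0+X\in\mathcal U$ we have $\phi(b(\omega)+\Lambda_\theta Y)-\phi_*(Y)=w(\Lambda_\theta X)$, which gives \eqref{C}.
\end{proof}

We fix $s_0$ so small that, in addition, $Q'<0$ on $[-s_1^2,\infty)$. We can now prove
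\begin{equation}\label{part}
\text{estimate \eqref{main} holds when } r^2-t^2\ge-s_1^2 .
\end{equation}
For $r^2-t^2\ge3$ this is \eqref{pt} with $\xi=0$, where $e^T=(t+r)/\rho$. For bounded $t+r$ it follows from Lemma \ref{far}. Each remaining point $(t,r\omega)$ equals $\Lambda_\theta Y$ with $Y$ in \eqref{seg}, $\theta\ge0$ and $e^\theta\simeq t+r$, so \eqref{C} applies.

\subsection{Estimates on a deformed hyperboloid}

Let $\HH=\{y\in\R^{1+3}:\sigma(y)=-1,\ y^0>0\}$. From now on $\nabla$ and $\operatorname{div}$ refer to its hyperbolic metric. Put $\varpi(y)=(y^0)^{-\gamma}$.

\begin{prop}\label{surf}
There is a smooth entire spacelike graph $\Sigma=\{t=\tau(x)\}$, with $\tau>0$, on which $\phi=q(s_0)$. Its future unit normal is a diffeomorphism onto $\HH$. The inverse map $Z:\HH\to\Sigma$ satisfies $\mathrm dZ=(s_0+B)\,\mathrm dy$, where $B$ is a symmetric tensor, and
\begin{equation}\label{Bbd}
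\sum_{j\le8}|\nabla^jB|+\sum_{j\le6}\big|\nabla^j\big(y^\alpha(\p_\alpha\phi)(Z(y))-q'(s_0)\big)\big|\lesssim\ez\varpi(y).
\end{equation}
Moreover, if $y=(\cosh\theta,\omega\sinh\theta)$ with $\theta\ge0$, then
\begin{equation}\label{pos}
\big|\Lambda_\theta^{-1}\big(Z(y)-b(\omega)-s_0y\big)\big|\lesssim\ez\varpi(y).
\end{equation}
\end{prop}

\begin{proof}
Consider a vertical line $t\mapsto b(\omega)+(t,r\omega)$, for $t\ge0$ and $r^2-t^2\ge-s_1^2$. On it $|\phi-Q(r^2-t^2)|\lesssim\ez$ by \eqref{part}. Since $Q$ is strictly decreasing, $\phi$ can equal $q(s_0)$ only where $r^2-t^2=-s_0^2+O(\ez)$. Near such points \eqref{C} shows that $\mathrm d\phi$ is timelike and $\p_t\phi>0$. Hence $\phi=q(s_0)$ at exactly one point of this part of the line.

By \eqref{cover} these lines account for all $|x|\ge1$. For $|x|<1$, and for times $O(\ez)$, we use Lemma \ref{far} instead. Consequently $\tau(x)=\inf\{t>0:\phi(t,x)=q(s_0)\}$ is finite and is attained transversally, so it is smooth.

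Now use the frame $Y\mapsto b(\omega)+\Lambda_\theta Y$. By \eqref{C} and the implicit function theorem, the level set $\{\phi=q(s_0)\}$ in a fixed neighbourhood of $(s_0,0)$ is a connected graph. This graph is $O(\ez e^{-\gamma\theta})$-close in $C^{10}$ to the hyperboloid $s_0\HH$. It meets $\Sigma$ by the first paragraph. It is therefore contained in $\Sigma$, because $\Sigma$ is closed and is open in the regular part of the level set. Every point of $\Sigma$ lies within $O(\ez)$ of $(s_0,0)$ in one of these frames, and there its normal has time component $\simeq e^\theta$ in the original coordinates.

It follows that $\Sigma$ is complete and that its shape operator is $s_0^{-1}I+O(\ez)$. The normal map is then a covering of $\HH$, hence a diffeomorphism. The bounds \eqref{Bbd} and \eqref{pos} follow from the $C^{10}$ closeness, since $s_0+B$ is the inverse of the shape operator.
\end{proof}

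\section{Estimates in the interior region}\label{s4}

\subsection{Bootstrap assumptions}

For $s\ge s_0$ define $\Psi(s,y)=Z(y)+(s-s_0)y$. Then $\mathrm d\Psi=y\dd s+(s+B)\dd y$, so the Minkowski metric becomes
\begin{equation}\label{metric}
-\mathrm ds^2+|(s+B)\dd y|^2 .
\end{equation}
Each $\Psi(s,\cdot)$ is a complete spacelike immersion. Its projection to $\R^3$ does not decrease lengths, so it is an entire graph. The height of this graph is strictly increasing in $s$ and is at least $s-s_0$. Thus $\Psi$ is a diffeomorphism onto the interior region $\{t\ge\tau(x)\}$.

Set $J=\det(s+B)$, $G=(s+B)^{-2}$ and $v=J^{1/2}(\phi-q(s))$. In the metric \eqref{metric}, equation \eqref{eq} becomes
\begin{equation}\label{veq}
v_{ss}-\operatorname{div}(G\nabla v)+M^2v=s^{-3/2}(c_0+c_1v+c_2v^2+c_3v^3),
\end{equation}
where
\begin{align*}
s^{-3/2}c_0&=J^{1/2}\big(3s^{-1}-\operatorname{tr}(s+B)^{-1}\big)q',\\
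s^{-3/2}c_1&=J^{-1/2}\big(\p_s^2J^{1/2}-\operatorname{div}(G\nabla J^{1/2})\big)+M^2-V''(q),\\
s^{-3/2}c_2&=-\tfrac12V'''(q)J^{-1/2},\qquad s^{-3/2}c_3=-J^{-1}.
\end{align*}
By Lemma \ref{prof} and \eqref{Bbd}, for $j\le6$,
\begin{equation}\label{coef}
|\nabla^jc_0|\lesssim\ez\varpi,\qquad |\nabla^j(c_1,c_2,c_3)|\lesssim1 .
\end{equation}
At $s=s_0$ we have $v=0$ and $|\nabla^jv_s|\lesssim\ez\varpi$ for $j\le6$. The bootstrap assumption is
\begin{equation}\label{bs}
|v|\le1\qquad\text{on }[s_0,\bar s]\times\HH .
\end{equation}

\begin{prop}\label{int}
If $\ez$ is small, \eqref{bs} implies $|v|\lesssim\ez\varpi$ on $[s_0,\bar s]\times\HH$, uniformly in $\bar s$. Consequently,
\begin{equation}\label{intdec}
|\phi(\Psi(s,y))-q(s)|\lesssim\ez\,\varpi(y)\,s^{-3/2}\qquad\text{for all }s\ge s_0,\ y\in\HH .
\end{equation}
\end{prop}

\subsection{Improved estimates in the interior region}

We now prove Proposition \ref{int}.

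\smallskip\noindent{\bf Step 1. The top order energy.} Fix $s_*\le\bar s$ and $y_*\in\HH$. For $s\le s_*$ let $\mathcal B_s$ be the ball with centre $y_*$ and radius $1+\frac54\log(s_*/s)$. Put
\[
E(s)=\sum_{j\le6}\int_{\mathcal B_s}\Big(|\nabla^jv_s|^2+G(\nabla\nabla^jv,\nabla\nabla^jv)+M^2|\nabla^jv|^2\Big).
\]
We apply $\nabla^j$ to \eqref{veq} and multiply by $\nabla^jv_s$. The boundary term has a favourable sign because $\|G\|^{1/2}\le\frac5{4s}$. So does the term containing $\p_sG\le0$. The derivatives of $G$ of order $1$ to $7$ are $O(s^{-3})$, and the curvature is constant. Hence
\[
\big|\nabla^j\operatorname{div}(G\nabla v)-\operatorname{div}(G\nabla\nabla^jv)\big|\lesssim s^{-3}|\nabla^{j+1}v|+s^{-2}\sum_{i\le j}|\nabla^iv| ,
\]
and the right side is $O(s^{-2}E^{1/2})$ in $L^2(\mathcal B_s)$. Moser's inequality holds uniformly on balls of radius at least $1$, so \eqref{bs} gives $\|(v^2,v^3)\|_{H^6(\mathcal B_s)}\lesssim E^{1/2}$. With \eqref{coef} we obtain
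\[
E'\lesssim s^{-3/2}\big(E+\ez\|\varpi\|_{L^2(\mathcal B_{s_0})}E^{1/2}\big),\qquad E(s_0)^{1/2}\lesssim\ez\|\varpi\|_{L^2(\mathcal B_{s_0})}.
\]
A ball of radius $R$ has volume $O(e^{2R})$, and on it $\varpi\le e^{\gamma R}\varpi(y_*)$. Since $\frac54(1+\gamma)\le\frac32$, Gronwall's inequality gives $E(s_*)^{1/2}\lesssim\ez\varpi(y_*)s_*^{3/2}$. By Sobolev embedding on the unit ball,
\begin{equation}\label{crude}
\sum_{j\le4}|\nabla^jv|\lesssim\ez\varpi s^{3/2}.
\end{equation}

\smallskip\noindent{\bf Step 2. The pointwise bound.} Let $m$ be the supremum of $|v|/(\ez\varpi)$ over $[s_0,\bar s]\times\HH$. It is finite by \eqref{crude}. On unit balls we have $\|v\|_{C^2}\lesssim\|v\|_{C^0}^{1/2}\|v\|_{C^4}^{1/2}$, and therefore
\[
|\operatorname{div}(G\nabla v)|\lesssim m^{1/2}\ez\varpi s^{-5/4}.
\]
For fixed $y$, equation \eqref{veq} now shows that $A=(v_s^2+M^2v^2)^{1/2}$ satisfies
\[
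\p_sA\lesssim s^{-3/2}(A+\ez\varpi)+m^{1/2}\ez\varpi s^{-5/4},\qquad A(s_0)\lesssim\ez\varpi .
\]
Hence $m\lesssim1+m^{1/2}$, and so $m\lesssim1$.

\smallskip\noindent{\bf Step 3. Continuation.} At $s=\bar s$ we have $|v|\lesssim\ez$. By Step 1, the $H^7\times H^6$ norms of $(v,v_s)$ on unit balls are bounded uniformly in their centres. Local well-posedness and finite speed of propagation then extend \eqref{bs} beyond $\bar s$. The same argument starts the bootstrap at $s_0$. Thus \eqref{bs} holds for every $\bar s$, and \eqref{intdec} follows because $J\simeq s^3$. \hfill$\square$

\subsection{Proof of Theorem \ref{thm1}}

By \eqref{part} it remains to treat the points
\[
P=b(\omega)+(t,r\omega)=b(\omega)+\varsigma y,\qquad \varsigma=\sqrt{t^2-r^2}\ge s_1,\quad y=(\cosh\theta,\omega\sinh\theta).
\]
By \eqref{pos}, the vector $P-\Psi(\varsigma,y)$ has size $O(\ez\varpi(y))$ in the frame $\Lambda_\theta$. By \eqref{metric}, the coordinate functions $\Psi^{-1}$ have bounded differentials in this frame as long as the hyperbolic coordinate stays within distance $1$ of $y$. Following the segment from $\Psi(\varsigma,y)$ to $P$, we find
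\[
P=\Psi(s,\tilde y),\qquad |s-\varsigma|+\operatorname{dist}(\tilde y,y)\lesssim\ez\varpi(y).
\]
Then \eqref{intdec} and Lemma \ref{prof} give
\[
|\phi(P)-q(\varsigma)|\le|\phi(P)-q(s)|+|q(s)-q(\varsigma)|\lesssim\ez\,(\varsigma/t)^\gamma\varsigma^{-3/2},
\]
which is \eqref{main}.

The covering statement is \eqref{cover}. Finally let $r\le1$, with $b$ replaced by $0$. For $t\le2$ we use Lemma \ref{far}. For $t\ge2$ the parameter $\theta$ is bounded, so \eqref{pos} remains true with $b=0$ and the argument above applies. \hfill$\square$

\section{The asymptotic shift}\label{s5}

We prove Theorem \ref{thm2}. Let $w=\phi(b(\omega)+\cdot)-\phi_*$. The function $\zeta=uQ'(\sigma)=-\p_{\ub}\phi_*$ solves the linearized equation, so
\begin{equation}\label{green}
\p^\alpha(\zeta\p_\alpha w-w\p_\alpha\zeta)=\zeta\big(\tfrac12V'''(\phi_*)w^2+w^3\big).
\end{equation}
We integrate over $\{t\ge0,\ u\le0,\ T\le T_1\}$, where $T=\log(\ub/\rho)$. There is no flux through the null plane $u=0$, because $\zeta$ vanishes on it and the conormal derivative is tangential. In $\mathscr W_\omega$ we have $|\zeta|+|D\zeta|\lesssim e^{-T}|\Phi'|$. So the flux through $T=T_1$ is $O(e^{-T_1}\|\bw(T_1)\|_\cX)$, which tends to $0$.

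The integral of the right side of \eqref{green} is $O(\ez^2)$. For $T\ge0$ this follows from \eqref{pt}. For $T\le0$ we have $t\le|x|/2$, and it follows from Lemma \ref{far}. Letting $T_1\to\infty$, we obtain
\[
\int_{x_1>0}Q'(|x|^2)\,(w+x_1\p_tw)(0,x)\dd x=O(\ez^2).
\]
At $t=0$, Lemma \ref{far} and Taylor's formula give
\[
w=w_0+2Q'\,\vec b\cdot x+O(\ez^2),\qquad \p_tw=w_1-2b^0Q'+O(\ez^2).
\]
The terms containing $b'$ integrate to zero by symmetry. Hence
\[
\int_{x_1>0}Q'\,(w_0+x_1w_1)\dd x=2f(\omega)\int_{x_1>0}x_1Q'^2\dd x+O(\ez^2).
\]
Since $Q'=\Phi'(|x|)/(2|x|)$, the last integral equals $\frac\pi4\int_0^\infty\rho\Phi'^2\dd\rho$. This proves \eqref{shift}.

Lorentz transformations fix $\phi_*$, so its Poincar\'e transforms are the functions $\phi_*(\cdot-c)$ with $c\in\R^{1+3}$. Suppose that $\phi-\phi_*(\cdot-c)\to0$ in $L^\infty_x$. With $X_T$ as in the proof of Proposition \ref{ext}, we have $\phi(b(\omega)+X_T)\to\Phi(1)\in(0,1)$. On the other hand,
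\[
\sigma(b(\omega)+X_T-c)=-\big(f(\omega)-c^0+\vec c\cdot\omega\big)e^T+O(1),
\]
and $Q$ tends to $0$ at $+\infty$ and to $1$ at $-\infty$. Therefore $f(\omega)=c^0-\vec c\cdot\omega$ for every $\omega$.

Now take $w_1=0$ and $w_0=\ez\chi$. Here $\chi\ge0$ is a nonzero test function, supported in $\{|x-e_1|\le\frac12\}$ and normalized so that \eqref{small} holds. The leading term of \eqref{shift} is $\ez f_1(\omega)$, where $f_1(e_1)\ne0$ and $f_1$ vanishes near $-e_1$. So $f_1$ lies at a positive distance from the space of affine functions on $\mathbb S^2$. For all small $\ez$ the function $f$ is not affine, and no such $c$ exists. \hfill$\square$

\end{document}
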